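\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{problem}{Minkowski Constant Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Mk}{\mathbb{M}}
\newcommand{\Od}{\mathbb{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}

\title[Minkowski's constant and sign uncertainty]{On Minkowski's constant and sign uncertainty for the norm form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Zimmert from 1981 asserts that every ideal class of a number field of large degree, signature $(r_1,r_2)$ and discriminant $D$ contains an integral ideal of norm at most $50.7^{-r_1/2}\,19.9^{-r_2}\sqrt{|D|}$.
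We replace these two constants by numbers strictly larger than $4\pi e^{1+\gamma}=60.83\ldots$ and $4\pi e^{\gamma}=22.38\ldots$, the constants of the Odlyzko--Poitou discriminant bound.
The estimate holds for arbitrary lattices, and so it also improves the bounds of Rogers and Mulholland for the product of $n$ homogeneous linear forms.
We further prove a sign uncertainty principle for the norm form, which shows that the estimate is out of reach of the Cohn--Elkies method.
\end{abstract}

\maketitle

\section{Introduction}

In order to find ideals of small norm in a given ideal class, Minkowski was led to the following question about lattices.
Given $n=r_1+2r_2$, let $V:=\R^{r_1}\times\Co^{r_2}$. Set $d_j=1$ if the $j$-th coordinate is real and $d_j=2$ if it is complex, and define
\[
\langle x,y\rangle:=\sum_j d_j\re(x_j\overline{y_j}),\qquad N(x):=\prod_j|x_j|^{d_j}.
\]
Volumes, dual lattices, and the Fourier transform
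\[
\widehat f(\xi)=\int_V f(x)e^{-2\pi i\langle x,\xi\rangle}\dd x
\]
are taken with respect to this inner product. A lattice is \emph{unimodular} if it has covolume $1$. Consider the quantities
\[
N(\Lambda):=\inf_{x\in\Lambda\setminus\{0\}}N(x),\qquad
\Mk(r_1,r_2):=\sup_{\Lambda\text{ unimodular}}N(\Lambda).
\]
Thus $\Mk(r_1,r_2)$ is the sharp constant in the problem of the product of $n$ homogeneous linear forms.
If $K$ is a number field of signature $(r_1,r_2)$ and discriminant $D_K$, then every ideal class of $K$ contains an integral ideal $\mathfrak a$ with $N\mathfrak a\le \Mk(r_1,r_2)\sqrt{|D_K|}$.

Minkowski showed that $\Mk(r_1,r_2)\le(4/\pi)^{r_2}n!/n^n$. After a series of refinements, Rogers \cite{Ro50} and Mulholland \cite{Mu60} obtained, for large $n$,
\begin{equation}\label{eq:RM}
\Mk(r_1,r_2)\le 32.5^{-r_1/2}\,15.7^{-r_2}.
\end{equation}
For ideal classes, Zimmert \cite{Zi81} used the functional equation of partial zeta functions to prove, again for large $n$, that one can take
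\begin{equation}\label{eq:Zimmert}
N\mathfrak a\le 50.7^{-r_1/2}\,19.9^{-r_2}\sqrt{|D_K|}.
\end{equation}
De la Maza \cite{Ma02} sharpened Zimmert's estimates in low degrees, but we know of no later improvement of the constants in \eqref{eq:Zimmert}.

Since $N\mathfrak a\ge1$, each of these results gives a lower bound for $|D_K|$. The explicit formula does better. By the work of Odlyzko, Serre and Poitou \cite{Od90,Po77}, we have $|D_K|^{-1/2}\le e^{o(n)}\,\Od(r_1,r_2)$, where
\begin{equation}\label{eq:Od}
\begin{split}
\Od(r_1,r_2)&:=(4\pi e^{1+\gamma})^{-r_1/2}(4\pi e^{\gamma})^{-r_2}\\
&\phantom{:}=(60.83\ldots)^{-r_1/2}(22.38\ldots)^{-r_2}
\end{split}
\end{equation}
and $\gamma$ is Euler's constant. That argument produces no ideals. Zimmert \cite{Zi81} and Oesterl\'e \cite{Oe85} found estimates stronger than \eqref{eq:Zimmert} for the geometric mean of the least norms in two \emph{twin} classes, whose product is the class of the different. These do not give the same bound for each class separately. We refer to the survey \cite{Od90} for these developments, which left the following question open.

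\begin{problem}
Does \eqref{eq:Zimmert} remain true, for every ideal class, with the constants of \eqref{eq:Od}? If so, are those constants the best possible?
\end{problem}

\subsection{Main results}
We answer the first question in the affirmative and the second in the negative. No arithmetic structure is needed.

\begin{theorem}\label{thm:lattice}
There exist absolute constants $\varepsilon>0$ and $n_0$ such that, whenever $n=r_1+2r_2\ge n_0$,
\[
\Mk(r_1,r_2)\le e^{-\varepsilon n}\,\Od(r_1,r_2).
\]
\end{theorem}

For real linear forms, Rogers' estimate $\limsup\Mk(n,0)^{1/n}\le 1/5.706\ldots$ is thereby improved to $\limsup\Mk(n,0)^{1/n}<1/7.799\ldots$ Our second main result is the corresponding improvement of \eqref{eq:Zimmert}.

\begin{theorem}\label{thm:ideal}
There exist absolute constants $A>4\pi e^{1+\gamma}$ and $B>4\pi e^\gamma$ with the following property. If $K$ is a number field of degree $n\ge n_0$ and signature $(r_1,r_2)$, then every ideal class of $K$ contains an integral ideal $\mathfrak a$ such that
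\[
N\mathfrak a\le A^{-r_1/2}B^{-r_2}\sqrt{|D_K|}.
\]
\end{theorem}

The numerical gain lies in the passage from \eqref{eq:RM} and \eqref{eq:Zimmert} to \eqref{eq:Od}. Our $\varepsilon$ is extremely small, and we do not determine the true exponential rate of $\Mk(r_1,r_2)$. The interest of having $\varepsilon>0$ is that $\Od(r_1,r_2)$ is a barrier for the usual Fourier analytic method, as we now explain.

Following Cohn \& Elkies \cite{CE03}, suppose that $f$ is a real, even Schwartz function on $V$, such that $\widehat f\ge0$, $f(0)<\widehat f(0)$, and $f(x)\le0$ if $N(x)\ge m$. Poisson summation then gives $\Mk(r_1,r_2)\le m$. The function $g=\widehat f-f$ satisfies $\widehat g=-g$ and $\widehat g(0)<0$, and it is nonnegative where $N\ge m$. This is the setting of the sign uncertainty principles of Bourgain, Clozel \& Kahane \cite{BCK10} and Cohn \& Gon\c calves \cite{CG19}, with the norm form in place of the Euclidean length. Sign conditions of this type already occur in \cite[\S4]{BCK10}.

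\begin{prop}\label{prop:sign}
Let $n\ge16$ and $m>0$. Let $g:V\to\R$ be a Schwartz function such that $\widehat g=\pm g$, $\widehat g(0)<0$, and $g(x)\ge0$ if $N(x)\ge m$. Then, for an absolute constant $C$,
\[
m\ge e^{-C\sqrt n\log n}\,\Od(r_1,r_2).
\]
\end{prop}

To cross this barrier, we use an averaging that resembles one in Gon\c calves, Oliveira e Silva \& Ramos \cite{GOeSR21}. Building on \cite{BCK10}, they turn a borderline sign condition into a strict one by averaging against a positive-definite measure $\tau*\widetilde\tau$, where $\tau=\delta_0+\delta_{x_0}$ and $\widetilde\tau$ is its reflection. The cost is small because rearrangement and volume estimates supply a \emph{short} vector $x_0$. In our argument $\tau$ has exponentially many atoms, all of them short vectors of the dual lattice, and the averaging becomes Weyl--van der Corput differencing. A rearrangement estimate keeps the cost below $C^n$. The outcome is a subconvexity bound which is uniform in $n$. It allows us to use auxiliary functions whose Mellin transforms grow too fast for Poisson summation alone.

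Several other ingredients have a history. The function $h_0$ below, the cubic polynomial, the term of high frequency, the saddle point analysis, and the proof of Proposition \ref{prop:sign} are adapted from OpenAI's determination of the Euclidean sign uncertainty constants in high dimensions \cite[Chapter 1]{OA26a}. The weight $1/\cosh(k/2)$ in $h_0$ is also the one used in \cite{Po77}. For a fixed number field, the Weyl bound for $\zeta_K$ is due to Heath-Brown \cite{HB88}. Compact sets of lattices which are invariant under the diagonal group are a classical tool; see \cite{Mc05}.

\subsection{Outline}
Theorem \ref{thm:lattice} is established in \S\ref{sec:lattice}, and Theorem \ref{thm:ideal} is deduced from it in \S\ref{sec:ideal}. Proposition \ref{prop:sign} is the subject of \S\ref{sec:sign}. Four lemmata are stated where they are first needed, and their proofs are collected in \S\ref{sec:lemmata}. The consequence for discriminants is discussed in \S\ref{sec:disc}.

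\subsection{Notation}
We assume $n\ge3$, so that $r:=r_1+r_2\ge2$, and we write $s=\sigma+it$. The letter $C$ denotes an \emph{absolute} constant, which may change from line to line. The dual of a lattice $L$ is $L^*$. We call a unimodular lattice $L$ \emph{admissible} if $N(L)\ge10^{-n}$.

The group $U:=\{u\in V:N(u)=1\}$ acts on $V$ by coordinatewise multiplication. Given $f:V\to\Co$ and $a>0$, set
\[
f^\flat(a):=\int_Uf(a^{1/n}u)\dd u,
\]
where the Haar measure is normalized so that $\int_Vf=\int_0^\infty f^\flat(a)\dd a$. Let
\[
\zeta(f,s):=\int_Vf(x)N(x)^{s-1}\dd x=\int_0^\infty f^\flat(a)a^{s-1}\dd a .
\]
The Gaussian $g_0(x):=e^{-\pi\langle x,x\rangle}$ is its own Fourier transform, and
\[
G(s):=\zeta(g_0,s)=\big(\pi^{-s/2}\Gamma(\tfrac s2)\big)^{r_1}\big((2\pi)^{1-s}\Gamma(s)\big)^{r_2}.
\]
Note that $G(1)=1$. We abbreviate $\Od=\Od(r_1,r_2)$, and observe that $8^{-n}<\Od<1$.

\section{Proof of Theorem \ref{thm:lattice}}\label{sec:lattice}

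The proof has four steps. Throughout the first two, we suppose that $m\ge10^{-n}$, and that there is a unimodular lattice $\Lambda$ with $N(\Lambda)\ge m$.

\medskip
\noindent\textit{Step 1. There exist nonnegative measures $\nu,\nu^*$, supported in $[m,\infty)$ and in $[m^*,\infty)$ for some $m^*>0$, respectively, such that}
\begin{equation}\label{eq:count}
\nu((0,X])+\nu^*((0,X])\le C^n(1+X)\qquad(X>0).
\end{equation}
\textit{The functions $Z(s):=\int a^{-s}\dd\nu(a)$ and $Z^*(s):=\int a^{-s}\dd\nu^*(a)$, defined for $\sigma>1$, extend meromorphically to $\Co$ and satisfy}
\begin{equation}\label{eq:FE}
G(s)Z(s)=G(1-s)Z^*(1-s).
\end{equation}
\textit{The only poles of \eqref{eq:FE} are simple poles at $1$ and $0$, with residues $1$ and $-1$.}

\smallskip
All of our lattice point counts come from the following rearrangement estimate.

\begin{lemm}\label{lem:count}
Suppose that $L$ or $L^*$ is admissible. Let $W(x)=\prod_jw_j(|x_j|)$, where each $w_j:[0,\infty)\to[0,\infty)$ is nonincreasing. Then
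\[
\sum_{x\in L}W(x)\le C^n\Big(W(0)+\int_VW\Big).
\]
\end{lemm}

Let $\mathcal X$ be the set of unimodular lattices $L$ with $N(L)\ge m$. It is nonempty, closed and $U$-invariant. Since $\langle x,x\rangle\ge nN(x)^{2/n}$, it is compact by Mahler's criterion. The group $U$ is abelian, so by the Markov--Kakutani theorem $\mathcal X$ carries a $U$-invariant probability measure. We denote the corresponding average over $L$ by $\Ex$.

Since $(uL)^*=\overline u^{-1}L^*$, the duals of the lattices in $\mathcal X$ also form a compact $U$-invariant set. The lengths of their nonzero vectors are therefore bounded below. Any vector for which $N(x)$ is small or zero can be made short by an element of $U$. Hence there exists $m^*>0$ such that $N(L^*)\ge m^*$ for all $L\in\mathcal X$. We will need no estimate for $m^*$.

The Radon measure $f\mapsto\Ex\sum_{x\in L\setminus\{0\}}f(x)$ is $U$-invariant and is carried by $\{N\ge m\}\simeq U\times[m,\infty)$. By the uniqueness of Haar measure, it is the product of $\mathrm du$ and a measure $\nu$ on $[m,\infty)$. Thus
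\begin{equation}\label{eq:theta}
\Theta_f(X):=\Ex\sum_{x\in L\setminus\{0\}}f(X^{-1/n}x)=\int f^\flat(a/X)\dd\nu(a).
\end{equation}
Define $\nu^*$ and $\Theta_f^*$ in the same way, with $L^*$ in place of $L$.

Let $f$ be the indicator function of $\{\max_j|x_j|\le1\}$. Then $f^\flat$ is nonincreasing and vanishes on $(1,\infty)$, and $\int f^\flat=2^{r_1}(2\pi)^{r_2}\le3^n$. Splitting the integral at $6^{-n}$, we find that
\[
1\le\pi^{r_2}=\int_0^1af^\flat(a)\dd a\le2^{-n}+\tfrac12f^\flat(6^{-n}).
\]
So $f^\flat\ge1$ on $(0,6^{-n}]$, and $\nu((0,X])\le\Theta_f(6^nX)$. The same holds for $\nu^*$, and \eqref{eq:count} follows from Lemma \ref{lem:count}. An integration by parts then gives
\begin{equation}\label{eq:tail}
\int_{[X,\infty)}a^{-1-\delta}\dd(\nu+\nu^*)\le C^n\delta^{-1}X^{-\delta}\qquad(X\ge10^{-n},\ 0<\delta\le1).
\end{equation}

The rest is Hecke's argument. For $\sigma>1$, \eqref{eq:theta} implies that $G(s)Z(s)=\int_0^\infty\Theta_{g_0}(X)X^{-s-1}\dd X$. Poisson summation gives $1+\Theta_{g_0}(X)=X(1+\Theta^*_{g_0}(1/X))$, and so
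\[
G(s)Z(s)=\frac1{s-1}-\frac1s+\int_0^1\big(\Theta_{g_0}(X)X^{-s}+\Theta_{g_0}^*(X)X^{s-1}\big)\frac{\mathrm dX}X.
\]
The integral is entire, since both theta functions vanish faster than any power of $X$ as $X\to0^+$. The same formula holds with the roles of $L$ and $L^*$ exchanged. This completes Step 1.

\medskip
\noindent\textit{Step 2. Let}
\[
Y(s):=Z^*(s)-\int_{(0,1)}a^{-s}\dd\nu^*(a),\qquad
\mu(\sigma):=\max\Big\{0,\frac{1-\sigma}3,\frac12-\frac{2\sigma}3,\frac12-\sigma\Big\}.
\]
\textit{Then, for every $T\ge8$ and $\sigma\in[-\frac12,\frac32]$,}
\begin{equation}\label{eq:weyl}
|Y(\sigma\pm iT)|\le C^n\,T^{n\mu(\sigma)}\log T.
\end{equation}

\smallskip
Fix once and for all a nonzero smooth function $\varphi:\R\to[0,1]$ supported in $[1,2]$. Set
\[
f(x):=N(x)^{-iT}\prod_j\varphi(|x_j|),\qquad f_v(x):=f(x+v)\overline{f(x)}.
\]

\begin{lemm}\label{lem:osc}
Let $\max_j|v_j|\le\frac12$, and set $\lambda_j:=1+T|v_j|$ and $\Pi(v):=\prod_j\lambda_j^{d_j}$. Then
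\begin{align*}
|\widehat f(\xi)|&\le C^nT^{-n/2}\prod_j(1+|\xi_j|/T)^{-4d_j},\\
|\widehat{f_v}(\xi)|&\le C^n\Pi(v)^{-1/2}\prod_j(1+|\xi_j|/\lambda_j)^{-4d_j}.
\end{align*}
\end{lemm}

Given $L\in\mathcal X$ and $y\ge1$, let $L_y:=y^{-1}L^*$. Define
\[
S:=y^{-n}\sum_{x\in L_y}f(x),\qquad R_L(y):=S-\widehat f(0)=\sum_{\xi\in L\setminus\{0\}}\widehat f(y\xi),
\]
where the last identity is Poisson summation. We claim that
\begin{equation}\label{eq:R}
|R_L(y)|\le C^n\beta(y)^n,\qquad
\beta(y):=\begin{cases}
1,&1\le y\le T^{1/3},\\
T^{1/6}y^{-1/2},&T^{1/3}\le y\le T^{2/3},\\
T^{1/2}y^{-1},&T^{2/3}\le y\le T,\\
T^{3/2}y^{-2},&y\ge T.
\end{cases}
\end{equation}
Since $|\widehat f(0)|\le C^nT^{-n/2}$, in the first two ranges it suffices to bound $S$. Lemma \ref{lem:count} gives $|S|\le C^n$, which settles the first range. Lemmata \ref{lem:count} and \ref{lem:osc} give $|R_L(y)|\le C^nT^{-n/2}(1+(T/y)^n)$, which settles the third. In the fourth range, every nonzero $\xi\in L$ satisfies
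\[
\prod_j(1+y|\xi_j|/T)^{-2d_j}\le(T/y)^{2n}N(\xi)^{-2}\le C^n(T/y)^{2n},
\]
and we apply Lemma \ref{lem:count} to the remaining factor $\prod_j(1+y|\xi_j|/T)^{-2d_j}$.

In the second range we average over short vectors. Let $\rho:=T^{-1/3}\le\frac12$ and $\mathcal B:=\{\max_j|x_j|\le\rho\}$. The box $\frac12\mathcal B$ has volume at least $\rho^n$, so one of its translates contains at least $(\rho y)^n\ge1$ points of $L_y$. Subtracting one of these points, we obtain a set $H\subseteq L_y$ with
\[
0\in H,\qquad H-H\subseteq\mathcal B,\qquad \#H\ge(\rho y)^n.
\]
Let $\tau:=\sum_{v\in H}\delta_v$. The sum of $\tau*f$ over $L_y$ equals $y^nS\,\#H$. By Lemma \ref{lem:count}, the support of $\tau*f$ contains at most $C^ny^n$ points of $L_y$. The Cauchy--Schwarz inequality therefore yields
\[
|y^nS\,\#H|^2\le C^ny^n\sum_{x\in L_y}|(\tau*f)(x)|^2=C^ny^n\int\sum_{x\in L_y}f_v(x)\dd(\tau*\widetilde\tau)(v).
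\]
The measure $\tau*\widetilde\tau$ is carried by $L_y\cap\mathcal B$, and each of its atoms has mass at most $\#H$. By Poisson summation and Lemmata \ref{lem:count} and \ref{lem:osc},
\[
y^{-n}\Big|\sum_{x\in L_y}f_v(x)\Big|\le\sum_{\xi\in L}|\widehat{f_v}(y\xi)|\le C^n\big(\Pi(v)^{-1/2}+\Pi(v)^{1/2}y^{-n}\big).
\]
On $\mathcal B$ we have $\Pi\le(2T\rho)^n$, and $\int_{\mathcal B}\Pi^{-1/2}\le C^n\rho^n(T\rho)^{-n/2}$. We sum over $v\in L_y\cap\mathcal B$, applying Lemma \ref{lem:count} to the dilates of $\Pi^{-1/2}\mathbf 1_{\mathcal B}$ and $\mathbf 1_{\mathcal B}$. The result is
\begin{align*}
|S|^2&\le C^n\big((\rho y)^{-n}+(T\rho)^{-n/2}+(T\rho)^{n/2}y^{-n}\big)\\
&=C^n\big(2(T^{1/3}/y)^n+T^{-n/3}\big).
\end{align*}
For $y\le T^{2/3}$ this is at most $C^n(T^{1/3}/y)^n$, and \eqref{eq:R} is proved.

Now let $\Theta(X):=\int_{[1,\infty)}f^\flat(a/X)\dd\nu^*(a)$. The function $f^\flat$ is supported in $[1,2^n]$. Hence $\Theta(X)=0$ if $X<2^{-n}$, and $\Theta(X)=\Theta_f^*(X)$ if $X\ge1$. For $X\le1$ we have $|\Theta(X)|\le\Theta^*_{|f|}(X)\le C^n$. Taking Mellin transforms, we obtain for $\sigma>1$ that
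\[
\zeta(f,s)Y(s)=\int_{2^{-n}}^1\Theta(X)\frac{\mathrm dX}{X^{s+1}}+\frac{\widehat f(0)}{s-1}+n\int_1^\infty\Ex R_L(y)\,y^{n(1-s)}\frac{\mathrm dy}y.
\]
By \eqref{eq:R}, this identity extends to $\sigma>-1$. Take $s=\sigma+iT$ with $\sigma\in[-\frac12,\frac32]$. The oscillation of $f$ then cancels in $\zeta(f,s)$, and $\zeta(f,s)\ge C^{-n}$. The first two terms on the right-hand side are at most $C^n$ in absolute value. On $[1,T]$, the function $\beta(y)y^{1-\sigma}$ attains its maximum at one of the points $1,T^{1/3},T^{2/3},T$, and this maximum is $T^{\mu(\sigma)}$. Beyond $T$ it is a constant multiple of $y^{-1-\sigma}$. So the last term is at most $C^nT^{n\mu(\sigma)}(n\log T+2)$. Since $Y(\overline s)=\overline{Y(s)}$, Step 2 follows.

\medskip
\noindent\textit{Step 3. Let $M\ge1$, $T:=e^{40M}$, and $\varepsilon:=1/\cosh(\pi T)$. There exist $\theta,\eta\in(0,\frac12)$, depending only on $M$, and a holomorphic function $h$ on $\{-1<\sigma<2\}$, real on the real axis, with $h(1-s)=h(s)$ and $h(1)=0$, such that $E:=Ge^h$ and $\Phi:=\log G+h$ satisfy:}
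\begin{itemize}
\item[(a)] \textit{$\Phi(\sigma)-\re\Phi(\sigma+it)\ge\frac{\theta n}8\log(1+t^2/\sigma^2)$, if $0<\sigma\le1+\eta$ and $|t|\le T$;}
\item[(b)] \textit{$|E(\sigma\pm iT)|\,T^{n\mu(\sigma)}\le C^ne^{-Mn}$, if $-\eta\le\sigma\le1+\eta$;}
\item[(c)] \textit{$\Phi'(1+\frac\eta2)\le\log\Od-\varepsilon n$;}
\item[(d)] \textit{$\Phi'(1+\eta)\ge0$ and $\Phi(1+\eta)-\eta\Phi'(1+\eta)\le-Mn$;}
\item[(e)] \textit{$\sigma E(\sigma)\ge C^{-n}$, if $0<\sigma\le1+\eta$.}
\end{itemize}

\smallskip
From now on, constants implied by $O(\cdot)$ and $\asymp$ may depend on $M$, but not on $(r_1,r_2)$. The constants $C$ do not depend on $M$. Define
\begin{gather*}
\omega(k):=\frac{r_1}{1-e^{-2k}}+\frac{r_2}{1-e^{-k}},\qquad J(\sigma,t):=\log\frac{G(\sigma)}{|G(\sigma+it)|},\\
h_0(s):=\int_0^\infty\Big(1-\frac{\cosh(k(s-\frac12))}{\cosh(k/2)}\Big)e^{-k}\omega(k)\frac{\mathrm dk}k .
\end{gather*}
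The next result explains the appearance of the constants in \eqref{eq:Od}.

\begin{lemm}\label{lem:h0}
The function $h_0$ is holomorphic on $\{-1<\sigma<2\}$, and $h_0(1-s)=h_0(s)$. Moreover:
\begin{itemize}
\item[(i)] $h_0(1)=0$ and $(\log G+h_0)'(1)=\log\Od$;
\item[(ii)] $J(\sigma,t)\ge\frac n4\log(1+t^2/\sigma^2)$, if $\sigma>0$;
\item[(iii)] $\re h_0(\sigma+it)-h_0(\sigma)\le J(\sigma,t)-\frac n4(1-\sigma)\log(1+t^2)$, if $0<\sigma\le1$;
\item[(iv)] $0\le\re h_0(\sigma+it)\le J(1,t)+Cn$ if $0\le\sigma\le1$, and $\re h_0(1+it)=J(1,t)$.
\end{itemize}
\end{lemm}

Given a large parameter $\ell$, set
\[
q(s):=\frac{\sin\pi s}{\cosh\pi T}+M\,\frac{1-\cos2\pi s}{\cosh2\pi T},\qquad
b(s):=\frac{\cosh(\ell(s-\frac12))-\cosh(\ell/2)}{\cosh(\ell(\frac12+\eta))},
\]
and define
\[
h_1:=h_0+nq,\qquad h:=(1-\theta)h_1+nb,\qquad\Psi:=\log G+(1-\theta)h_1 .
\]
The first term of $q$ produces the gain, since $q'(1)=-\pi\varepsilon$. The second makes $E$ small near $\pm iT$ and $1\pm iT$, where Step 2 saves nothing. Both $q$ and $b$ are invariant under $s\mapsto1-s$ and vanish at $1$. For every $\ell>0$,
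\begin{equation}\label{eq:b}
|b(\sigma+it)|\le2,\qquad\re b(\sigma+it)\le b(\sigma)\qquad(-\eta\le\sigma\le1+\eta).
\end{equation}
We choose $\theta$ small, then $\eta$ small, and then $\ell$ large. Each of $\frac1n\log G$ and $\frac1nh_0$ is a combination of two fixed functions with coefficients $\frac{r_1}n,\frac{r_2}n\in[0,1]$. The continuity arguments below are therefore uniform in the signature, and the three choices depend only on $M$.

For (a), first let $0<\sigma\le1$ and $|t|\le T$. We have $\sin\pi\sigma\le\pi(1-\sigma)$ and $-\cos2\pi\sigma\le4(1-\sigma)$. Also, $0\le\cosh(ct)-1\le(t/T)^2\cosh(cT)$ for $c>0$. Consequently,
\[
\re q(\sigma+it)-q(\sigma)\le(\pi+4M)(1-\sigma)\frac{t^2}{T^2}\le\frac{1-\sigma}4\log(1+t^2),
\]
because concavity gives $\log(1+t^2)\ge(t/T)^2\log(1+T^2)\ge80M(t/T)^2$. By Lemma \ref{lem:h0}(iii), it follows that $\re h_1(\sigma+it)-h_1(\sigma)\le J(\sigma,t)$. Hence
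\[
\Psi(\sigma)-\re\Psi(\sigma+it)\ge\theta J(\sigma,t)\ge\frac{\theta n}4\log(1+t^2/\sigma^2).
\]
For $1\le\sigma\le\frac32$ and $|t|\le T$, Taylor's formula shows that the $\sigma$-derivative of the left-hand side is $O(nt^2)=O(n\log(1+t^2))$. If $\eta$ is small enough, then the lower bound persists up to $\sigma=1+\eta$, with $8$ in place of $4$. Since $\Phi=\Psi+nb$, property (a) now follows from \eqref{eq:b}.

For (b), first let $0\le\sigma\le1$, and write $\kappa:=\min\{\sigma,1-\sigma\}$. Stirling's formula, Lemma \ref{lem:h0}(iv), and the definitions of $q$ and $\mu$ give, in turn,
\begin{align*}
\log|G(\sigma+iT)|&\le-J(1,T)-\tfrac n2(1-\sigma)\log T+Cn,\\
\re h_0(\sigma+iT)&\le J(1,T)+Cn,\\
n\re q(\sigma+iT)&\le n(2-M\cos2\pi\sigma)\le n(2-M+2\pi M\kappa),\\
n\mu(\sigma)\log T&=\tfrac n2(1-\sigma)\log T-\tfrac{40}6Mn\kappa .
\end{align*}
Since $\frac{40}6>2\pi$, the sum of the four lines is at most $(C-M)n$. For small $\theta$ and $\eta$, replacing $h_1$ by $(1-\theta)h_1$ and enlarging the range of $\sigma$ to $[-\eta,1+\eta]$ increases this bound by at most $n$. The term $nb$ adds at most $2n$. This proves (b).

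For (c), Lemma \ref{lem:h0}(i) gives $(\log G+h_1)'(1)=\log\Od-\pi\varepsilon n$. So $\Psi'(1+\frac\eta2)\le\log\Od-2\varepsilon n$ if $\theta$ and $\eta$ are small. We now fix $\theta$ and $\eta$. As $\ell\to\infty$,
\[
b'(1+\tfrac\eta2)\le\ell e^{-\ell\eta/2}\to0,\qquad b'(1+\eta)=\ell\tanh\big(\ell(\tfrac12+\eta)\big)\to\infty,
\]
while $|b(1+\eta)|\le2$. Thus (c) and (d) hold for large $\ell$.

Finally, on $(0,1+\eta]$ we have $G(\sigma)\ge C^{-n}\sigma^{-r}$, $h_0\ge-Cn$, $q\ge-1$, and $b\ge-2$. This gives (e), and completes Step 3.

\medskip
\noindent\textit{Step 4. The contradiction.}
Let $M$ be a large absolute constant, and let $T,\varepsilon,\eta,h$ be as in Step 3. Suppose that some unimodular lattice satisfies $N(\Lambda)\ge m:=e^{-\varepsilon n}\Od$. Then $m\ge10^{-n}$, so Steps 1 and 2 apply. We show that this is impossible if $n$ is large. Set
\[
P(s):=\big(s^2+\tfrac\eta8\big)\big(1+\tfrac\eta4-s\big),\qquad P^*(s):=P(1-s).
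\]
Then $P(1)-P(0)=\frac\eta8$, and
\begin{equation}\label{eq:Psign}
P<0\ \text{ on }[1+\tfrac\eta2,1+\eta],\qquad P^*>0\ \text{ on }[0,1+\eta].
\end{equation}

Let $\mathcal I_\sigma$ denote the segment from $\sigma-iT$ to $\sigma+iT$. Let $\mathcal C_\sigma$ denote the polygonal path with successive vertices $-\eta-iT$, $\sigma-iT$, $\sigma+iT$, $-\eta+iT$. We integrate $PEZ$ around the rectangle $[-\eta,1+\eta]\times[-T,T]$. On the top, left and bottom sides we use \eqref{eq:FE} and substitute $s\mapsto1-s$. The residue theorem gives
\[
\frac\eta8=\frac1{2\pi i}\int_{\mathcal I_{1+\eta}}PEZ\dd s-\frac1{2\pi i}\int_{\mathcal C_{1+\eta}}P^*EZ^*\dd s.
\]
Write $Z^*(s)=Y(s)+\int_{(0,1)}a^{-s}\dd\nu^*$. By \eqref{eq:weyl} and (b), the horizontal parts of the integral of $P^*EY$ are $O(C^ne^{-Mn})$. Everything else can be expanded by Fubini's theorem, and so
\begin{equation}\label{eq:sumrule}
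\frac\eta8=\int F\dd\nu-\int F^*\dd\nu^*+O(C^ne^{-Mn}).
\end{equation}
Here $F$ and $F^*$ are the real-valued functions
\[
F(a):=\frac1{2\pi i}\int_{\mathcal I_{1+\eta}}PEa^{-s}\dd s,\qquad
F^*(a):=\frac1{2\pi i}\int P^*Ea^{-s}\dd s,
\]
where the last integral is over $\mathcal I_{1+\eta}$ if $a\ge1$, and over $\mathcal C_{1+\eta}$ if $a<1$. We claim that $F\le0$ on $[m,\infty)$ and $F^*\ge0$ on $(0,\infty)$, up to negligible errors.

Letting $t\to0$ in (a), we see that $\Phi''(\sigma)\ge\theta n/(4\sigma^2)$. Hence $\Phi'$ is an increasing bijection from $(0,1+\eta]$ onto $(-\infty,\log a_1]$, where $a_1:=e^{\Phi'(1+\eta)}\ge1$. For $0<a\le a_1$, define $\sigma_a$ by $\Phi'(\sigma_a)=\log a$.

\begin{lemm}\label{lem:saddle}
Let $Q$ be a fixed real polynomial. As $n\to\infty$, uniformly in the signature and in $a\in(0,a_1]$,
\[
\frac1{2\pi i}\int_{\mathcal I_{\sigma_a}}Q(s)E(s)a^{-s}\dd s=\frac{E(\sigma_a)a^{-\sigma_a}}{\sqrt{2\pi\Phi''(\sigma_a)}}\big(Q(\sigma_a)+o(1)\big).
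\]
Moreover, $\Phi''(\sigma_a)\asymp n/\sigma_a^2$.
\end{lemm}

We distinguish three ranges of $a$, and take $n$ sufficiently large.

First, consider $F(a)$ for $m\le a\le a_1$, and $F^*(a)$ for $1\le a\le a_1$. In both cases $\sigma_a\ge1+\frac\eta2$, by (c). Move the segment $\mathcal I_{1+\eta}$ to $\mathcal I_{\sigma_a}$. By Lemma \ref{lem:saddle} and \eqref{eq:Psign}, the new vertical integral is negative in the case of $F$, and positive in the case of $F^*$. Since $\mu\ge0$ and $a\ge10^{-n}$, property (b) shows that the horizontal segments contribute $O(C^ne^{-Mn}a^{-1-\eta/2})$. By \eqref{eq:tail}, these errors add up to $O(C^ne^{-Mn})$ in \eqref{eq:sumrule}.

Next, let $a>a_1$. Then $F(a)$ and $F^*(a)$ are $O(E(1+\eta)a^{-1-\eta})$, by (a). In view of \eqref{eq:tail} and (d), their total contribution is
\[
O\big(C^nE(1+\eta)a_1^{-\eta}\big)=O(C^ne^{-Mn}).
\]

It remains to consider $F^*(a)$ for $a<1$. Move the path $\mathcal C_{1+\eta}$ to $\mathcal C_{\sigma_a}$; no pole is crossed, since $\sigma_a>0$. On the new path $|a^{-s}|\le a^{-\sigma_a}$, so by (b) the horizontal segments contribute $O(C^ne^{-Mn}a^{-\sigma_a})$. By Lemma \ref{lem:saddle}, \eqref{eq:Psign} and (e), the vertical segment contributes at least $c\,n^{-1/2}C^{-n}a^{-\sigma_a}$, where $c>0$ depends only on $M$.

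None of the constants $C$ depends on $M$. We may therefore fix $M$ so that $e^M\ge2C^2$ for each of them. For large $n$, it follows that $F^*(a)>0$ for all $a<1$, and \eqref{eq:sumrule} becomes
\[
\frac\eta8\le O(2^{-n}).
\]
This is false once $n$ exceeds an absolute constant $n_0$. The proof of Theorem \ref{thm:lattice} is complete.

\section{Proof of Theorem \ref{thm:ideal}}\label{sec:ideal}

Embed $K$ in $V$ by means of its archimedean places, so that $N(x)=|N_{K/\mathbb Q}(x)|$ for $x\in K$. Given an ideal class, choose a fractional ideal $\mathfrak b$ in the inverse class. Our measure on $V$ is $2^{r_2}$ times Lebesgue measure, and so $\mathfrak b$ is a lattice of covolume $\sqrt{|D_K|}\,N\mathfrak b$.

For each nonzero $x\in\mathfrak b$, the ideal $x\mathfrak b^{-1}$ is integral, lies in the given class, and has norm $N(x)/N\mathfrak b$. These norms are positive integers, so their infimum is attained by some ideal $\mathfrak a$. Rescaling $\mathfrak b$ to be unimodular and applying Theorem \ref{thm:lattice}, we obtain
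\[
N\mathfrak a\le e^{-\varepsilon n}\,\Od\,\sqrt{|D_K|}.
\]
This is the assertion, with $A=4\pi e^{1+\gamma+2\varepsilon}$ and $B=4\pi e^{\gamma+2\varepsilon}$.

\section{Proof of Proposition \ref{prop:sign}}\label{sec:sign}

Since $\int_0^\infty g^\flat=\widehat g(0)<0$, we may normalize $g$ so that $\int_0^\infty|g^\flat|=1$. The negative part of $g^\flat$ then has mass at least $\frac12$, and it vanishes on $[m,\infty)$. As in \cite{BCK10,GOeSR21}, this forces mass to concentrate:
\begin{equation}\label{eq:half}
\int_0^m|g^\flat(a)|\dd a\ge\frac12 .
\end{equation}

We use Tate's local functional equation \cite{Ta67} in each coordinate. It states that the tempered distribution $N^{s-1}/G(s)$ extends to an entire function of $s$, and that its Fourier transform is obtained by replacing $s$ with $1-s$. Hence
\[
\Omega(s):=\frac{\zeta(g,s)}{G(s)e^{h_0(s)}}
\]
is holomorphic on the closed strip $0\le\sigma\le1$, and $\Omega(1-s)=\pm\Omega(s)$. The function $\zeta(g,s)$ is bounded for $\frac12\le\sigma\le1$. By Stirling's formula and Lemma \ref{lem:h0}(iv), $\Omega$ therefore grows at most exponentially in the strip. Moreover, $|\Omega(1+it)|=|\zeta(g,1+it)|\le1$. By symmetry and the Phragm\'en--Lindel\"of principle, $|\Omega|\le1$ throughout the strip.

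Let $\delta:=n^{-1/2}$ and $\sigma:=1-\delta$, so that $\delta n\ge4$. Parts (iii) and (i) of Lemma \ref{lem:h0}, together with Taylor's formula, give
\[
|\zeta(g,\sigma+it)|\le\frac{G(\sigma)e^{h_0(\sigma)}}{1+t^2}\le\frac{\Od^{-\delta}e^{C\delta^2n}}{1+t^2}\le\frac{C\,\Od^{-\delta}}{1+t^2}.
\]
By Mellin inversion, $|g^\flat(a)|\le C\,\Od^{-\delta}a^{\delta-1}$ almost everywhere. Inserting this into \eqref{eq:half}, we find that $(m/\Od)^\delta\ge\delta/C$. The proposition follows upon taking logarithms.

\section{Proofs of Lemmata}\label{sec:lemmata}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Both sides are linear in $W$. By the layer cake representation of each $w_j$ and a limiting argument, it suffices to consider the indicator function of a box $\{|x_j|\le\rho_j\text{ for all }j\}$, with $0<\rho_j<\infty$. Define $\rho$ by $\rho^n=\prod_j\rho_j^{d_j}$. The box has volume at least $\rho^n$.

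Suppose that $L$ is admissible. The open boxes with radii $\rho_j/(20\rho)$ centered at the points of $L$ are disjoint, for otherwise some nonzero $x\in L$ would satisfy $N(x)<10^{-n}$. Comparing volumes, we see that the original box contains at most $(1+20\rho)^n\le C^n(1+\rho^n)$ points of $L$. This proves the lemma for admissible $L$.

Suppose that $L^*$ is admissible. The indicator function of the box is at most $e^{\pi n}g_0((x_j/\rho_j)_j)$. By Poisson summation and the case already settled, the number of points of $L$ in the box is at most
\[
e^{\pi n}\rho^n\sum_{\xi\in L^*}g_0\big((\rho_j\xi_j)_j\big)\le C^n\rho^n(1+\rho^{-n}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:osc}]
Both Fourier transforms are products of $r$ integrals over $\R$ or $\Co$, of real dimension $d\in\{1,2\}$, of the form
\[
I=\int\chi(x)e^{i\lambda\psi(x)-2\pi i\langle x,\xi\rangle}\dd x .
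\]
Here $\chi$ is supported in $\{1\le|x|\le2\}$, and its derivatives of each order are bounded by absolute constants. For $f$, we have $\lambda=T$ and $\psi=-d\log|x|$. For $f_v$, writing $v$ for the relevant coordinate, we have $\lambda=T|v|$ and $\psi=-d|v|^{-1}\log|1+v/x|$. (If $v=0$, then $\lambda=0$, and we may use the first phase.)

On $\{\frac34\le|x|\le3\}$, the derivatives of $\psi$ of each order are uniformly bounded. Locally, $\psi$ is the real part of a holomorphic function whose second derivative has modulus
\[
\frac d{|x|^2}\qquad\text{or}\qquad\frac{d\,|2x+v|}{|x|^2|x+v|^2}.
\]
The Hessian determinant of $\psi$ is, up to sign, the $d$-th power of this quantity. It is therefore bounded away from zero. It suffices to show that
\begin{equation}\label{eq:I}
|I|\le C(1+\lambda)^{-d/2}\big(1+|\xi|/(1+\lambda)\big)^{-8}.
\end{equation}

If $|\xi|\ge C_1(1+\lambda)$, for a large absolute constant $C_1$, then the full phase has gradient comparable to $|\xi|$. Nine integrations by parts give $|I|\le C|\xi|^{-9}$, which implies \eqref{eq:I}. For the remaining $\xi$, we use a fixed partition of unity to assume that $\chi$ is supported in a ball on which $|\nabla\psi(x)-\nabla\psi(x')|\ge|x-x'|/C$. The function $x\mapsto(\psi(x+z)-\psi(x))/|z|$ then has bounded derivatives, and gradient bounded below, on the support of $\chi(\cdot+z)\chi$. Three integrations by parts give
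\begin{align*}
|I|^2&\le\int\Big|\int\chi(x+z)\chi(x)e^{i\lambda(\psi(x+z)-\psi(x))}\dd x\Big|\dd z\\
&\le C\int_{|z|\le4}(1+\lambda|z|)^{-3}\dd z\le C(1+\lambda)^{-d}.
\end{align*}
This proves \eqref{eq:I}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:h0}]
Write $c_k(s):=\cosh(k(s-\frac12))/\cosh(k/2)$, and note that
\[
\max\Big\{\frac n2,\frac n{2k}\Big\}\le\omega(k)\le n\Big(1+\frac1k\Big).
\]
As $k\to0$, the difference $1-c_k(s)$ vanishes to second order, locally uniformly in $s$. Also $|c_k(s)|\le2e^{k(|\sigma-1/2|-1/2)}$. So $h_0$ is holomorphic for $-1<\sigma<2$. The symmetry and the identity $h_0(1)=0$ are clear. Furthermore,
\begin{gather*}
h_0'(1)=-\int_0^\infty\Big(\frac{r_1}{4\cosh^2(k/2)}+\frac{r_2}{e^k+1}\Big)\dd k=-\frac{r_1}2-r_2\log2,\\
(\log G)'(1)=-\frac{r_1}2\log(4\pi e^\gamma)-r_2\log(2\pi e^\gamma).
\end{gather*}
Adding these two identities gives (i).

For $x>0$, we have the classical formulae
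\[
\frac{\Gamma(x)^2}{|\Gamma(x+it)|^2}=\prod_{j\ge0}\Big(1+\frac{t^2}{(x+j)^2}\Big),\qquad
\int_0^\infty\frac{1-\cos kt}{k}e^{-kx}\dd k=\frac12\log\Big(1+\frac{t^2}{x^2}\Big).
\]
Together, they show that
\[
J(\sigma,t)=\int_0^\infty(1-\cos kt)e^{-k\sigma}\omega(k)\frac{\mathrm dk}k .
\]
Part (ii) follows, since $\omega\ge\frac n2$.

Now let $0\le\sigma\le1$. Then $\re c_k(\sigma+it)=c_k(\sigma)\cos kt$, with $0<c_k(\sigma)\le1$ and $c_k(1)=1$. Hence
\[
0\le\re h_0(\sigma+it)-h_0(\sigma)\le J(1,t),
\]
with equality on the right if $\sigma=1$. Since $0\le h_0(\sigma)\le Cn$, this gives (iv). Finally, the inequalities $e^{-k\sigma}-e^{-k}\ge(1-\sigma)ke^{-k}$ and $k\omega(k)\ge\frac n2$ imply that
\[
J(\sigma,t)-J(1,t)\ge\frac n4(1-\sigma)\log(1+t^2)\qquad(0<\sigma\le1),
\]
and (iii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:saddle}]
Write $\sigma=\sigma_a$. The function $\Phi(s)+r\log s$ extends holomorphically to a neighborhood of $[0,1+\eta]\times[-T,T]$, and its first three derivatives are $O(n)$ on this rectangle. Together with the lower bound $\Phi''(\sigma)\ge\theta n/(4\sigma^2)$, this yields
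\[
\Phi''(\sigma)\asymp n/\sigma^2,\qquad\Phi'''(\sigma+it)=O(n/\sigma^3)\qquad(|t|\le T).
\]
Substitute $t=w/\sqrt{\Phi''(\sigma)}$. The integral in the lemma becomes
\[
\frac{E(\sigma)a^{-\sigma}}{2\pi\sqrt{\Phi''(\sigma)}}\int_{|w|\le T\sqrt{\Phi''(\sigma)}}Q(\sigma+it)\,e^{\Phi(\sigma+it)-\Phi(\sigma)-it\Phi'(\sigma)}\dd w .
\]
The exponent equals $-w^2/2+O(|w|^3/\sqrt n)$, and $Q(\sigma+it)=Q(\sigma)+O(|w|/\sqrt n)$. If $\theta n\ge8$, then property (a) and Bernoulli's inequality bound the integrand by a constant multiple of
\[
(1+cw^2/n)^{-\theta n/8}\le(1+c\theta w^2/8)^{-1},
\]
where $c>0$ depends only on $M$. The tails of the integral are thus uniformly small, and its range of integration exhausts $\R$ as $n\to\infty$. The integral therefore equals $\sqrt{2\pi}\,Q(\sigma)+o(1)$, uniformly.
\end{proof}

\section{From ideal classes to discriminants}\label{sec:disc}

Minkowski's original application of his constant was to discriminants. Since every nonzero integral ideal has norm at least $1$, Theorem \ref{thm:ideal} has the following immediate consequence.

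\begin{prop}\label{prop:disc}
With $A>4\pi e^{1+\gamma}$ and $B>4\pi e^\gamma$ as in Theorem \ref{thm:ideal}, every number field of degree $n\ge n_0$ satisfies $|D_K|\ge A^{r_1}B^{2r_2}$.
\end{prop}

This goes past the Odlyzko--Poitou bound without using the Euler product or the zeros of $\zeta_K$. We do not claim it as the strongest discriminant bound now available. Following \cite{OA26b}, zero-free half-planes for Dedekind zeta functions have recently been announced; see \cite{Li26} and the references therein. Inserting such a half-plane into the explicit formula also improves the constants in \eqref{eq:Od}, and by a larger amount. That argument concerns $\zeta_K$ as a whole, and it does not yield Theorem \ref{thm:lattice} or Theorem \ref{thm:ideal}: the zeta function of a single ideal class, like the function $Z$ of Step 1, has in general no Euler product.

\end{document}
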